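# The Ensemble Kalman Filter and Pesin's Entropy Formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ensemble Kalman filters are mostly applied to chaotic systems, whereas the theory comparing them with the true filtering distribution concerns linear or nearly linear models. We consider deterministic nonlinear dynamics, partially observed with noise of size $\varepsilon$, and determine exactly when a square root filter with vanishing inflation and a rarely used safeguard is asymptotically Bayesian as $\varepsilon\to0$. We assume detectability, but no hyperbolicity, mixing or filter stability. For a stationary signal, the long-time relative entropy between the true forecast of the next observation and the ensemble forecast converges to the sum of the positive Lyapunov exponents minus the Kolmogorov–Sinai entropy. If this number is zero, as it is for Sinai–Ruelle–Bowen (SRB) measures, then the Gaussian defined by the ensemble is within Wasserstein distance $o(\varepsilon)$ of the true filter, uniformly in time. If it is positive, even the ensemble mean is suboptimal at leading order. We deduce a time-uniform Bernstein–von Mises theorem on the unstable subspace, with the exact asymptotic minimum mean square error. The positive results apply to the classical Lorenz attractor, with one observed coordinate and four ensemble members.

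## 1 Introduction

### 1.1 Context

The ensemble Kalman filter [12] replaces Bayes' rule by an update that is exact only for Gaussian distributions. Carrillo, Hoffmann, Stuart and Vaes [7] bounded the resulting error, in the mean field limit and over a finite horizon, by the distance of the true filter from Gaussianity. They verified that this distance is small for nearly constant vector fields. Nearly affine models and finite ensembles were treated in [6]. Time-uniform comparisons with the true filter have since been obtained for linear models [9, 10, 16]. The open problems listed in [7, Section 4] include long times, deterministic dynamics, square root filters, and proving that small noise makes the true filter nearly Gaussian. Together they ask whether the method is approximately Bayesian on the chaotic systems for which it was designed.

For such systems it is known that the true filter and suitable ensemble filters track the signal at the level of the noise [13, 25, 26]. This does not compare their shapes, which live on that same scale. Small-noise approximations of nonlinear filters are studied in [18, 23]. The closest result to ours is that of Paulin, Jasra, Crisan and Beskos [22], who prove Gaussian approximation of the filter for chaotic systems on a fixed time window. For uniformly hyperbolic maps, Oljača, Kuna and Bröcker [21] prove that the true filter is stable and has densities along unstable manifolds.

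The long-time problem has a difficulty that is absent on a fixed window. The dynamics keep magnifying the fine structure of the prior up to the observed scale, and there is no model noise to smooth it. Whether the filter becomes Gaussian therefore depends on the prior at arbitrarily small scales. We show that one classical invariant decides the matter. Our contributions are:

1. a time-uniform stability theorem, which controls the error in the filtering distribution by the error in forecasting the observations (Theorem 1);
2. the identification of the latter error with the defect in Pesin's entropy formula, which gives a necessary and sufficient condition for the filter to be asymptotically Bayesian (Theorems 2 and 4);
3. a description of the limiting Gaussian (Theorem 3), and an application to the Lorenz equations (Corollary 5).

Several ingredients have precedents. Riccati equations with stationary coefficients were studied in [4], and the collapse of noise-free Kalman covariances onto the unstable-neutral subspace in [3]. The information flow in the Kalman–Bucy filter is analyzed in [20]. Entropy is related to state estimation in [17], and numerically to ensemble filter error in [8]. Passing from observation forecasts to filters by deconvolution and observability is an idea of van Handel [30]. To our knowledge, the use of the entropy formula to prove that a filter is Gaussian is new.

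### 1.2 Overview of Paper

The rest of this section sets up the problem. Section 2 defines the algorithm and derives the two main theorems from auxiliary results. Section 3 treats the Gaussian limit, non-stationary signals and examples, and Section 4 discusses limitations. Appendix A concerns the linear filter along an orbit. Appendices B and C contain the remaining proofs.

### 1.3 Notation

We write $|\cdot|$ and $\|\cdot\|$ for the Euclidean and operator norms, and $\preceq$ for the order on symmetric matrices. A probability measure $\mu$ has mean $\mathcal M(\mu)$, covariance $\mathcal C(\mu)$ and Gaussian projection $\mathsf G\mu=\mathcal N(\mathcal M(\mu),\mathcal C(\mu))$. Pushforward is denoted by $\sharp$, the quadratic Wasserstein distance by $W_2$, relative entropy by $\mathrm{KL}$, Shannon entropy by $\mathsf H$ and mutual information by $\mathsf I$. Constants $c,C>0$ may change from line to line. They never depend on $\varepsilon$, $\delta$, time or the initial law.

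Let $\nu$ be a compactly supported invariant probability measure of a smooth map $\Psi$ of $\mathbb R^d$. Denote its Kolmogorov–Sinai entropy by $h_\nu$ and the Lyapunov exponents at $u$ by $\lambda_1(u),\dots,\lambda_d(u)$. Set
$$
\Lambda_\nu=\int\sum_{r=1}^d\max\{\lambda_r,0\}\,\mathrm d\nu,\qquad \Delta_\nu=\Lambda_\nu-h_\nu .
$$
Ruelle's inequality states that $\Delta_\nu\ge0$, and *Pesin's entropy formula* is the equality $\Delta_\nu=0$. For $C^2$ diffeomorphisms, the formula holds if and only if $\nu$ is an SRB measure, meaning that its conditional measures on unstable manifolds are absolutely continuous [19]. We use this characterization only in interpretation and examples.

### 1.4 Filtering Distribution

The signal and data are
$$
u_{j+1}=\Psi(u_j),\qquad y_{j+1}=Hu_{j+1}+\varepsilon\eta_{j+1}, \tag{1.1}
$$
where $H\in\mathbb R^{k\times d}$, $u_0\sim\mu_0$, and the $\eta_j\sim\mathcal N(0,I)$ are independent of each other and of $u_0$. Let $Y_j=(y_1,\dots,y_j)$. The *true filter* is $\mu_j=\mathrm{Law}(u_j\mid Y_j)$, and its mean is $\bar m_j$. The *true forecast* $p_j$ is the density of $y_j$ given $Y_{j-1}$.

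A general noise covariance is reduced to (1.1) by whitening. A nonlinear observation function with bounded first and second derivatives can be appended to the state, which changes neither $h_\nu$ nor $\Lambda_\nu$.

## 2 The Ensemble Kalman Filter

### 2.1 The Algorithm

The following assumption is in force throughout.

**Assumption 1.**

- **(H1)** The map $\Psi$ is $C^2$, with bounded first and second derivatives. There is a compact set $X$ with $\Psi(X)\subset X$ and $\mu_0(X)=1$.
- **(H2)** There are $\theta\in(0,1)$ and $L\ge\max\{1,\sup\|D\Psi\|\}$ such that, for all $n\ge1$, $u,v\in X$ and $w\in\mathbb R^d$,
$$
\begin{aligned}
|\Psi^nu-\Psi^nv|&\le L\theta^n|u-v|+L\sum_{i=1}^n\theta^{n-i}|H\Psi^iu-H\Psi^iv|,\\
|D\Psi^n(u)w|&\le L\theta^n|w|+L\sum_{i=1}^n\theta^{n-i}|HD\Psi^i(u)w|.
\end{aligned}
$$

The global bounds in (H1) can be arranged by a cut-off away from $X$. Condition (H2) is a standard form of nonlinear detectability [27]. Its second inequality follows from the first when $X$ is the closure of its interior. It holds under the squeezing property used in [25, 26]. It also holds whenever some delay map $u\mapsto(H\Psi u,\dots,H\Psi^lu)$ is an injective immersion on $X$.

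The safeguard uses a crude *reference estimator*. This is any function $z_j\in X$ of $Y_j$ such that
$$
|z_j-u_j|\le C\Big(\theta^j+\varepsilon\sum_{i=1}^j\theta^{j-i}|\eta_i|\Big). \tag{2.1}
$$
One always exists: by (H2) we may take $z_j=\Psi^jv$, where $v\in X$ minimizes $\sum_{i\le j}\theta^{j-i}|y_i-H\Psi^iv|$. A recursive choice for the Lorenz equations is given in Section 3.3.

Fix an inflation parameter $\delta=\delta(\varepsilon)$ and set
$$
\varepsilon^{1/10}\le\delta\le1,\qquad \lim_{\varepsilon\to0}\delta=0,\qquad M=\varepsilon^{-1/5},\qquad j_\varepsilon=\varepsilon^{-1/4}.
$$
These exponents are not optimized. The filter carries a probability measure $\mu_j^K$, a measurable function of $Y_j$, with mean $m_j$ and covariance $\varepsilon^2P_j$. It is initialized arbitrarily and updated in three steps.

1. **Safeguard.** If $|m_j-z_j|>\varepsilon M$ or $\operatorname{tr}P_j>M^2$, *reset*: let $\mu_j^*$ be a measure with mean $z_j$ and covariance $\varepsilon^2I$. Otherwise let $\mu_j^*=\mu_j^K$.
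2. **Prediction.** Set $\widehat m_{j+1}=\mathcal M(\Psi_\sharp\mu_j^*)$ and $\widehat P_{j+1}=\varepsilon^{-2}\mathcal C(\Psi_\sharp\mu_j^*)+\delta I$.
3. **Analysis.** Set $S_{j+1}=H\widehat P_{j+1}H^{\mathsf T}+I$ and $K_{j+1}=\widehat P_{j+1}H^{\mathsf T}S_{j+1}^{-1}$. Let $\mu^K_{j+1}$ be a measure with
$$
m_{j+1}=\widehat m_{j+1}+K_{j+1}(y_{j+1}-H\widehat m_{j+1}),\qquad P_{j+1}=(I-K_{j+1}H)\widehat P_{j+1}.
$$

The only requirement on the measures $\mu=\mu_j^K,\mu_j^*$ is that, for some fixed $\kappa$,
$$
\int|v-\mathcal M(\mu)|^4\,\mu(\mathrm dv)\le\kappa\,\big(\operatorname{tr}\mathcal C(\mu)\big)^2. \tag{2.2}
$$
Empirical measures on $N$ points satisfy (2.2) with $\kappa=N$. Thus square root filters [28] with any fixed ensemble size $N\ge d+1$ are covered. Gaussians satisfy (2.2) with $\kappa=3$, which covers the Gaussian projected filter of [7]. The mean field filter of [7], with artificial model noise $\mathcal N(0,\varepsilon^2\delta I)$, is covered if its law is replaced by its Gaussian projection whenever (2.2) fails.

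The *ensemble forecast* of $y_j$ is $q_j=\mathcal N(H\widehat m_j,\varepsilon^2S_j)$. We measure errors by
$$
\mathcal D_j=\frac{\mathbb E\,W_2(\mu_j,\mathsf G\mu_j^K)^2}{\varepsilon^2},\qquad
\mathcal E_j=\frac{\mathbb E|u_j-m_j|^2-\mathbb E|u_j-\bar m_j|^2}{\varepsilon^2},\qquad
\mathcal R_j=\mathbb E\,\mathrm{KL}(p_j\|q_j).
$$
These are the error in distribution, the excess mean square error, and the regret in the logarithmic score. Both filters have spread $O(\varepsilon)$, so tracking estimates give only $\mathcal D_j=O(1)$. The question is whether $\mathcal D_j\to0$. Total variation cannot replace $W_2$ here, since $\mu_j$ may be supported on a set of zero volume.

### 2.2 Stability Theorem

The three errors are small together, whatever the initial law.

**Theorem 1 (Stability).** *For every $\alpha>0$ there are $n\ge1$, $C_\alpha$ and $\varepsilon_\alpha>0$ such that, for all $\varepsilon<\varepsilon_\alpha$, all $j\ge j_\varepsilon$ and all $\mu_0$ on $X$,*
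$$
c\,\mathcal R_j-C\varepsilon^{3/100}\le\mathcal E_j\le\mathcal D_j\le\alpha+C_\alpha\sum_{i=0}^{n-1}\mathcal R_{j-i}.
$$

**Remark.** By Lemma B.1, the probability of any reset during $[j_\varepsilon,J]$ is at most $J\exp(-\varepsilon^{-1/30})$. After an initial transient, the algorithm therefore coincides with the ordinary inflated filter for a stretched exponentially long time, with high probability.

The proof uses three results from Appendix B.

1. For $j\ge j_\varepsilon/2$, the quantities $(u_j-m_j)/\varepsilon$ and $P_j$ are close to their counterparts for a linear Kalman filter along the true orbit. In particular they have bounded moments, so $\mathcal D_j\le C$. See Lemma B.1.
2. For such $j$, we have $\mathcal R_j\le C\mathcal E_j+C\varepsilon^{3/100}$. See Lemma B.2.
3. If $\sum_{i<n}\mathcal R_{j-i}\to0$ along a sequence with $\varepsilon\to0$ and $j\ge j_\varepsilon$, then $\limsup\mathcal D_j\le C\theta^{2n}$. See Lemma B.3.

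*Proof of Theorem 1.* The first inequality is item 2. The second holds because $\mathcal E_j=\varepsilon^{-2}\mathbb E|m_j-\bar m_j|^2$ and $W_2$ dominates the distance between means. For the third, choose $n$ so that the bound in item 3 is less than $\alpha$. If the claim fails, there is a sequence of noise levels tending to zero, times and initial laws whose $r$th term satisfies $\mathcal D_j>\alpha+r\sum_{i<n}\mathcal R_{j-i}$. By item 1 the sum tends to zero. This contradicts item 3. ∎

### 2.3 Approximation Theorem

Our main result computes the regret. The measure $\nu$ below need not be ergodic, may have zero Lyapunov exponents, and is not used by the algorithm.

**Theorem 2 (Accuracy and the Entropy Formula).** *Let $\mu_0=\nu$ be invariant. Then*
$$
\lim_{\varepsilon\to0}\ \limsup_{j\to\infty}\ |\mathcal R_j-\Delta_\nu|=0. \tag{2.3}
$$

*(a) If $\Delta_\nu=0$, then $\displaystyle\lim_{\varepsilon\to0}\ \sup_{j\ge j_\varepsilon}\ (\mathcal D_j+\mathcal E_j+\mathcal R_j)=0$.*

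*(b) If $\Delta_\nu>0$, then $\displaystyle\liminf_{\varepsilon\to0}\ \liminf_{j\to\infty}\ \mathcal E_j\ge c\,\Delta_\nu>0$, and the same holds for $\mathcal D_j$.*

Let $\iota_j=(y_j-H\widehat m_j)/\varepsilon$, and let $\varphi_j$ be the density of $\mathcal N(Hu_j,\varepsilon^2I)$. Writing $p_j/q_j=(\varphi_j/q_j)/(\varphi_j/p_j)$ and taking the expected logarithm at $y_j$ gives
$$
\mathcal R_j=\mathcal K_j-\mathcal I_j,\qquad
\mathcal K_j=\tfrac12\mathbb E\big[\log\det S_j+\iota_j^{\mathsf T}S_j^{-1}\iota_j-k\big],\qquad
\mathcal I_j=\mathsf I(u_0;y_j\mid Y_{j-1}). \tag{2.4}
$$
The first term depends on the linearized dynamics, and the second on the information that the signal produces. Appendix C proves the following.

1. As $\varepsilon\to0$, $\mathcal K_j\to\Lambda_\nu$ uniformly in $j\ge j_\varepsilon/2$. See Lemma C.1.
2. For each $\varepsilon$, $\mathcal I_j$ decreases in $j$ to a limit $\mathcal I_\infty$, and $\mathcal I_\infty\to h_\nu$ as $\varepsilon\to0$. See Lemma C.2.

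*Proof of Theorem 2.* The two items and (2.4) give (2.3). Since $\mathcal I_j\ge\mathcal I_\infty$, they also give
$$
\limsup_{\varepsilon\to0}\ \sup_{j\ge j_\varepsilon/2}\mathcal R_j\le\Delta_\nu .
$$
If $\Delta_\nu=0$, insert this in the upper bound of Theorem 1 and let $\alpha\to0$ to obtain (a). Part (b) follows from (2.3) and the lower bound of Theorem 1. ∎

## 3 Generalizations and Examples

### 3.1 The Gaussian Limit

In this subsection, suppose that $\Psi$ is injective on $X$ and that $D\Psi$ is invertible there. For $\nu$-almost every $u$, let $E^+(u)$ be the Oseledets subspace of the strictly positive exponents. The Fisher information of the past observations on this subspace is
$$
\mathcal J_u(w)=\sum_{i\ge0}|HD\Psi^{-i}(u)w|^2,\qquad w\in E^+(u).
$$
Let $P_\infty(u)$ be the covariance of the Gaussian measure on $E^+(u)$ with density proportional to $e^{-\mathcal J_u/2}$. Lemma A.4 shows that it is well defined and bounded. Set $V_\nu=\int\operatorname{tr}P_\infty\,\mathrm d\nu$.

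**Theorem 3 (Bernstein–von Mises).** *Let $\mu_0=\nu$ be invariant. If $\Delta_\nu=0$, then, uniformly in $j\ge j_\varepsilon$ as $\varepsilon\to0$,*
$$
\mathbb E\,W_2\Big(\mathrm{Law}\big(\tfrac{u_j-\bar m_j}{\varepsilon}\,\big|\,Y_j\big),\ \mathcal N\big(0,P_\infty(u_j)\big)\Big)^2\to0,
\qquad \frac{\mathbb E|u_j-\bar m_j|^2}{\varepsilon^2}\to V_\nu .
$$
*If $\Delta_\nu>0$, then $\limsup_{\varepsilon\to0}\limsup_{j\to\infty}\varepsilon^{-2}\mathbb E|u_j-\bar m_j|^2\le V_\nu-c\Delta_\nu$.*

*Proof.* Lemmas B.1, A.2 and A.4, together with stationarity, give
$$
\mathbb E\|P_j-P_\infty(u_j)\|\to0,\qquad \varepsilon^{-2}\mathbb E|u_j-m_j|^2\to V_\nu,
$$
uniformly in $j\ge j_\varepsilon$ and whatever the value of $\Delta_\nu$. Centring two measures does not increase their $W_2$ distance, and $W_2(\mathcal N(0,P),\mathcal N(0,P'))^2\le d\|P-P'\|$. The claims now follow from Theorem 2. ∎

### 3.2 Non-Stationary Signals

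Let $\nu$ be an ergodic invariant measure on $X$. Say that $\mu_0$ is *attracted by* $\nu$ if $u_0\sim\mu_0$ can be coupled with some $v_0$ such that $\mathrm{Law}(v_0)\ll\nu$ and $|\Psi^ju_0-\Psi^jv_0|\to0$ almost surely.

This includes every $\mu_0\ll\nu$. For the SRB measure of a transitive uniformly hyperbolic attractor of a $C^2$ diffeomorphism, it also includes every law with a Lebesgue density in a trapping region. Indeed, the orbit eventually lies on a local stable leaf of a Markov rectangle. Resample its position on that leaf from the conditional law of $\nu$, and iterate the new point backwards. The result has law $\ll\nu$ by absolute continuity of the stable foliation.

Write $\langle\cdot\rangle_J$ for the average over $1\le j\le J$.

**Theorem 4 (Non-Stationary Signals).** *If $\mu_0$ is attracted by $\nu$, then*
$$
\lim_{\varepsilon\to0}\limsup_{J\to\infty}|\langle\mathcal R\rangle_J-\Delta_\nu|=0,\qquad
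\liminf_{\varepsilon\to0}\liminf_{J\to\infty}\langle\mathcal E\rangle_J\ge c\Delta_\nu .
$$
*Moreover, $\lim_{\varepsilon\to0}\limsup_{J\to\infty}\langle\mathcal D\rangle_J=0$ if and only if $\Delta_\nu=0$.*

*Proof.* The first limit follows from (2.4) and the time-averaged statements of Lemmas C.1 and C.2. For the rest, average Theorem 1 over $j$. The finitely many terms with $j<j_\varepsilon$ are finite by (B.4) and do not affect the limits in $J$. ∎

### 3.3 Examples

Consider the Lorenz equations
$$
\dot x_1=10(x_2-x_1),\qquad \dot x_2=28x_1-x_2-x_1x_3,\qquad \dot x_3=x_1x_2-\tfrac83x_3 .
$$
A large closed ball $X$ centred at $(0,0,38)$ is forward invariant. Let $\Psi$ be the time-$\tau$ map, cut off away from $X$, and let $H=(1,0,0)$.

**Corollary 5 (Lorenz Attractor).** *There is $\tau_0>0$ such that, for every fixed $\tau\in(0,\tau_0)$ and for $u_0$ drawn from the physical measure of the Lorenz attractor, the conclusions of Theorem 2(a) and the limits in Theorem 3 hold. In particular they hold for a square root filter with four members.*

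*Proof.* Building on Tucker's theorem [29], it is proved in [1, Section 1] that the physical measure satisfies the entropy formula for the time-one map. Both sides of the formula are linear in $\tau$, so $\Delta_\nu=0$.

We verify (H2) by the squeezing argument of [15, 25]. The difference $w=(w_1,w')$ of two solutions in $X$ satisfies $|\dot w|\le C|w|$ and
$$
\tfrac12\tfrac{\mathrm d}{\mathrm dt}|w'|^2\le-|w'|^2+C|w_1||w'|.
$$
Hence, for small $\tau$,
$$
|w'(\tau)|\le e^{-\tau}|w'(0)|+C\tau|w_1(0)|+C\tau^2|w(0)|\le\theta|w(0)|,\qquad\theta=1-\tau/2 .
$$
Thus $|\Psi u-\Psi v|\le\theta|u-v|+|H\Psi u-H\Psi v|$ on $X$. Iterating and differentiating gives (H2). ∎

In this example $z_{j+1}$ may be obtained by replacing the first coordinate of $\Psi(z_j)$ by $y_{j+1}$ and projecting onto $X$. Then $|z_{j+1}-u_{j+1}|\le\theta|z_j-u_j|+\varepsilon|\eta_{j+1}|$, which gives (2.1).

The Hénon maps $(x_1,x_2)\mapsto(1-ax_1^2+x_2,\,bx_1)$, with $x_1$ observed, exhibit both alternatives. Condition (H2) holds because $x_2$ is a multiple of the previous value of $x_1$. For a set of parameters of positive measure there is a chaotic SRB measure [2], and Theorem 2(a) applies. For large $a$ the non-wandering set is a hyperbolic horseshoe [11]. This is not an attractor, so each of its invariant measures has $\Delta_\nu>0$ [5, Theorem 4.11], and Theorem 2(b) applies.

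## 4 Discussion and Future Directions

For detectable deterministic dynamics and small noise, the filters of Section 2.1 are asymptotically Bayesian exactly when the signal produces as much entropy as its Lyapunov exponents allow. Several questions remain.

(i) We obtain no rate in Theorem 2(a). A rate would require quantitative information on the convergence $\mathcal I_\infty\to h_\nu$.

(ii) Our constants depend on $d$, and full-rank inflation requires $N\ge d+1$. The rank of $P_\infty$ is only the number of positive exponents. We do not prove that ensembles of about that size give the same conclusion.

(iii) The safeguard makes the bounds valid for all times. We do not know which systems allow it to be removed.

(iv) Multiplicative inflation, perturbed observations with a finite ensemble, and infinite-dimensional dynamics are not treated.

## A Auxiliary Results

Let $\mathcal A$ be the set of matrix sequences $a=(A_j)_{j\in\mathbb Z}$ with $\|A_j\|\le L$ whose products $A_{n,j}=A_{n-1}\cdots A_j$ satisfy
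$$
|A_{n,j}w|\le L\theta^{n-j}|w|+L\sum_{i=j+1}^n\theta^{n-i}|HA_{i,j}w|,\qquad n>j,\quad w\in\mathbb R^d. \tag{A.1}
$$
This set is compact in the product topology and invariant under the shift $\sigma$. By (H2) it contains the sequence $A_j=D\Psi(u_j)$ along any two-sided orbit in $X$. The same holds for a forward orbit if we put $A_j=0$ for $j<0$.

Given $a\in\mathcal A$ and $Q_j\succeq0$, consider the Riccati recursion
$$
\widehat P_{j+1}=A_jP_jA_j^{\mathsf T}+Q_j,\qquad P_{j+1}=(I-K_{j+1}H)\widehat P_{j+1}, \tag{A.2}
$$
with $S_{j+1}$ and $K_{j+1}$ as in the analysis step. Put $F_{j+1}=(I-K_{j+1}H)A_j$ and $F_{n,j}=F_n\cdots F_{j+1}$. We recall that $K_j=P_jH^{\mathsf T}$ and that, for every matrix $K'$,
$$
P_j\preceq(I-K'H)\widehat P_j(I-K'H)^{\mathsf T}+K'K'^{\mathsf T}, \tag{A.3}
$$
with equality for $K'=K_j$. In particular (A.2) is monotone in $P_j$ and $Q_j$.

**Lemma A.1.** *There is a constant $B\ge1$ such that the following hold for all $a\in\mathcal A$, $\delta\in(0,1]$ and $n\ge j$.*

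*(a) If all $\|Q_i\|\le2$, then $\|P_n\|\le B/2+Ce^{-c(n-j)}\|P_j\|$. If also $P_j=I$, then $\|P_n\|\le B$.*

*Let $c_0=1/(2+\|H\|^2)$. Call a solution* regular *on an interval if $\frac\delta2I\preceq Q_i\preceq2I$ and $c_0\delta I\preceq P_i\preceq BI$ there. The lower bound on $P_{i+1}$ follows from that on $Q_i$.*

*(b) A regular solution on $[j,n]$ satisfies $\|F_{n,j}\|\le C\delta^{-1/2}e^{-c\delta(n-j)}$.*

*(c) Two regular solutions on $[j,n]$ with the same $a$ satisfy*
$$
\|P_n-P_n'\|\le C\delta^{-1}e^{-c\delta(n-j)}+C\delta^{-2}\max_{j\le i<n}\|Q_i-Q_i'\|.
$$

*Proof.* (a) Fix $l$ with $2L^2\theta^{2l}\le1/4$, and let $O$ stack the matrices $HA_{i,j}$ for $j<i\le j+l$. By (A.1),
$$
|A_{j+l,j}w|^2\le\tfrac14|w|^2+C|Ow|^2 .
$$
The map $(w/2,\sqrt C\,Ow)\mapsto A_{j+l,j}w$ therefore extends to a linear contraction. Hence $A_{j+l,j}=R+ZO$ with $\|R\|\le1/2$ and $\|Z\|\le C$.

Now $P_{j+l}$ is the least error covariance in the linear Gaussian model with prior $\mathcal N(0,P_j)$ and model noise covariances $Q_i$. Apply $Z$ to the $l$ observations of that model. The error of this estimator is $R$ times the initial state, plus independent noise of bounded covariance. Thus $\|P_{j+l}\|\le\|P_j\|/4+C$. Together with $\|P_{i+1}\|\le L^2\|P_i\|+2$, this proves (a) for large enough $B$. The remark on lower bounds follows from $P_{i+1}^{-1}=\widehat P_{i+1}^{-1}+H^{\mathsf T}H$.

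(b) Since $A_iP_iA_i^{\mathsf T}\preceq L^2BI$, we have $\widehat P_{i+1}\succeq(1+c\delta)A_iP_iA_i^{\mathsf T}$. Equality in (A.3) then gives $P_{i+1}\succeq(1+c\delta)F_{i+1}P_iF_{i+1}^{\mathsf T}$. Iterate, and use $P_j\succeq c_0\delta I$ and $P_n\preceq BI$.

(c) Iterate the identity $P_i-P_i'=(I-K_iH)(\widehat P_i-\widehat P_i')(I-K_i'H)^{\mathsf T}$ and apply (b) to both solutions. ∎

Take $Q_i=\delta I$. By Lemma A.1, the solutions started from $I$ at time $-n$ converge as $n\to\infty$, uniformly in $a$. The limit is a regular two-sided solution $P_j^\delta(a)=P_0^\delta(\sigma^ja)$. We mark all associated quantities by the superscript $\delta$. Extend the noise $\eta_i$ to $i\in\mathbb Z$ and define
$$
e_j^\delta=-\sum_{i\le j}F_{j,i}^\delta K_i^\delta\eta_i,\qquad \widehat e_j^{\,\delta}=A_{j-1}e_{j-1}^\delta .
$$
For fixed $a$ these vectors are centred Gaussian. Denote their covariances by $\Sigma_j^\delta$ and $\widehat\Sigma_j^\delta$. By uniform convergence, all these matrices are continuous functions of $a$.

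**Lemma A.2.** *As $\delta\downarrow0$, $P^\delta$ decreases to a solution $P^0$ of (A.2) with $Q=0$, and*
$$
P_j^0\preceq\Sigma_j^\delta\preceq P_j^\delta .
$$
*Every bounded two-sided solution with $Q=0$ is bounded above by $P^0$.*

*Proof.* Let $U_j=\sum_{i\le j}F^\delta_{j,i}(I-K_i^\delta H)(I-K_i^\delta H)^{\mathsf T}(F_{j,i}^{\delta})^{\mathsf T}$. Consider a bounded two-sided solution with $Q=\delta'I$, where $\delta'\ge0$. Iterate (A.3) with $K'=K_i^\delta$ from time $-n$, and let $n\to\infty$ using Lemma A.1(b). This shows that the solution is at most $\Sigma_j^\delta+\delta'U_j$, with equality for $P^\delta$ itself. Hence
$$
P_j^{\delta'}\preceq\Sigma_j^\delta+\delta'U_j\preceq P_j^\delta\qquad\text{for }0<\delta'\le\delta .
$$
Letting $\delta'\to0$ proves the first assertions. Taking $\delta'=0$ and then letting $\delta\to0$ proves the last. ∎

Given an invariant measure $\nu$, let $\mathbb E_\nu$ denote expectation when $A_j=D\Psi(u_j)$ along a two-sided stationary orbit with marginal $\nu$.

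**Lemma A.3.** *We have $\frac12\mathbb E_\nu\log\det S_0^0=\Lambda_\nu$.*

*Proof.* Let $O_n$ stack the matrices $HA_{i,0}$ for $1\le i\le n$. Consider the solution with $Q=0$ and $P_0=\Pi\preceq BI$. We claim that
$$
\prod_{i=1}^n\det S_i=\det(I+O_n\Pi O_n^{\mathsf T})\ge c\det(I+A_{n,0}\Pi A_{n,0}^{\mathsf T}). \tag{A.4}
$$
Both sides of the equality are the determinant of the covariance of the first $n$ observations in the linear model. For the inequality, (A.1) gives $A_{n,0}^{\mathsf T}A_{n,0}\preceq C(I+O_n^{\mathsf T}O_n)$. Conjugate by $\Pi^{1/2}$ and use $\det(I+ZZ^{\mathsf T})=\det(I+Z^{\mathsf T}Z)$.

By Oseledets' theorem [24], almost surely the singular values of $A_{n,0}$ have exponential growth rates $\lambda_r(u_0)$. Moreover, there is an orthonormal basis $(w_r)$ with $n^{-1}\log|A_{n,0}w_r|\to\lambda_r(u_0)$. Stationarity, (A.4) and Hadamard's inequality give
$$
\mathbb E_\nu\log\det S_0^0\le\frac1n\mathbb E_\nu\log\det(I+BO_n^{\mathsf T}O_n)\le\mathbb E_\nu\sum_{r=1}^d\frac1n\log\big(1+B|O_nw_r|^2\big).
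$$
The last integrand is bounded, and its limit superior is at most $2\sum_r\max\{\lambda_r,0\}$. Thus $\mathbb E_\nu\log\det S_0^0\le2\Lambda_\nu$.

Conversely, $P^\delta$ dominates the solution with $Q=0$ and $\Pi=c_0\delta I$. Therefore
$$
\mathbb E_\nu\log\det S_0^\delta\ge\frac1n\mathbb E_\nu\log\det\big(I+c_0\delta A_{n,0}A_{n,0}^{\mathsf T}\big)-\frac Cn .
$$
The right-hand side tends to $2\Lambda_\nu$ as $n\to\infty$. Now let $\delta\to0$. ∎

**Lemma A.4.** *In the setting of Section 3.1, $P_\infty$ is well defined and bounded, and $P_j^0=P_\infty(u_j)$ almost surely along the stationary orbit.*

*Proof.* Backward iterates of $w\in E^+(u)$ decay exponentially, so $\mathcal J_u(w)<\infty$. Apply (A.1) from time $-n$ to time $0$ and let $n\to\infty$. This gives $|w|^2\le C\mathcal J_u(w)$, so $P_\infty$ is well defined and bounded.

The identity
$$
\mathcal J_{u_{j+1}}(A_jw)=\mathcal J_{u_j}(w)+|HA_jw|^2
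$$
shows that $P_j:=P_\infty(u_j)$ solves (A.2) with $Q=0$. By Lemma A.2, $P_j\preceq P_j^0$, and so $S_j\preceq S_j^0$.

Apply (A.4) with $\Pi=P_\infty(u_0)$, whose range is $E^+(u_0)$. The right-hand side is at least a positive constant, depending on $u_0$, times $|\det(A_{n,0}|_{E^+})|^2$. Fatou's lemma gives $\mathbb E_\nu\log\det S_0\ge2\Lambda_\nu$. By Lemma A.3, it follows that $S_j=S_j^0$ almost surely.

Hence the positive semidefinite matrix $N_j=\widehat P_j^0-\widehat P_j$ satisfies $HN_j=0$. The two analysis steps then subtract the same matrix, so $P_j^0-P_j=N_j$ and $N_n=A_{n,0}N_0A_{n,0}^{\mathsf T}$. In particular $HA_{i,0}N_0^{1/2}=0$ for all $i\ge1$, and (A.1) gives $\|N_n\|\le C\theta^{2n}$. Since $(N_n)$ is stationary, it vanishes. ∎

## B Technical Results for Theorem 1

From now on $\varepsilon$ is sufficiently small, and $P_j,\widehat P_j,S_j,K_j$ refer to the ensemble filter. Let $a\in\mathcal A$ be any random sequence, independent of the noise, with $A_j=D\Psi(u_j)$ for $j\ge0$. Set
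$$
e_j=\frac{u_j-m_j}{\varepsilon},\qquad \widehat e_j=\frac{u_j-\widehat m_j}{\varepsilon},\qquad T=\lceil\varepsilon^{-1/8}\rceil .
$$

**Lemma B.1 (Linearization).** *Let $j\ge j_\varepsilon/2$. With probability at least $1-\exp(-\varepsilon^{-1/30})$ there is no reset during $(j-2T,j]$. For every $p\ge1$, each of*
$$
P_j-P_j^\delta,\qquad \widehat P_j-\widehat P_j^\delta,\qquad e_j-e_j^\delta,\qquad \widehat e_j-\widehat e_j^{\,\delta}
$$
*has $L^p$ norm at most $C_p\varepsilon^{3/100}$. In particular $P_j,\widehat P_j,e_j,\widehat e_j$ are bounded in every $L^p$.*

*Proof.* Let $\beta=\varepsilon^{-1/50}$. Let $\Omega_j$ be the event that
$$
|\eta_i|\le\beta,\qquad |e_i^\delta|\le\beta,\qquad |z_i-u_i|\le\varepsilon\beta\qquad\text{for all }i\in[j-4T,j].
$$
We have $j\ge5T$ and $\theta^T\le\varepsilon$, and $\Sigma_i^\delta\preceq BI$ by Lemma A.2. Hence (2.1) and Gaussian tail bounds give
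$$
\mathbb P(\Omega_j^c)\le CTe^{-c\beta^2}\le\exp(-\varepsilon^{-1/30}).
$$
Steps 1–3 take place on $\Omega_j$ and within this time window. Stars denote values after the safeguard.

*Step 1: a perturbed linear filter.* The safeguard ensures that $|e_i^*|\le2M$ and $\operatorname{tr}P_i^*\le M^2$. By (2.2), the function $v\mapsto v-u_i$ has norm at most $C\varepsilon M$ in $L^4(\mu_i^*)$. The Taylor remainder $\Psi(v)-\Psi(u_i)-A_i(v-u_i)$ thus has norm at most $C\varepsilon^2M^2$ in $L^2(\mu_i^*)$. Consequently
$$
\begin{aligned}
\widehat e_{i+1}&=A_ie_i^*+r_i,& |r_i|&\le C\varepsilon M^2=C\varepsilon^{3/5},\\
\widehat P_{i+1}&=A_iP_i^*A_i^{\mathsf T}+Q_i,& \|Q_i-\delta I\|&\le C\varepsilon M^3=C\varepsilon^{2/5}\le\delta/2 .
\end{aligned} \tag{B.1}
$$
Between resets, therefore, $P_i$ solves (A.2) and
$$
e_{i+1}=F_{i+1}e_i^*+(I-K_{i+1}H)r_i-K_{i+1}\eta_{i+1}. \tag{B.2}
$$
Suppose that there is no reset in $(s,i)$ and that the solution started from $P_s^*$ is regular on $[s,i]$. Then Lemma A.1(b) gives
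$$
|e_i|\le C\delta^{-1/2}e^{-c\delta(i-s)}|e_s^*|+C\delta^{-3/2}\beta. \tag{B.3}
$$
Here $\delta^{-3/2}\beta\le\varepsilon^{-17/100}=o(M)$. Also, $e^{-c\delta T}$ is smaller than any power of $\varepsilon$.

*Step 2: resets.* No reset occurs at a time $i$ at which $|e_i|\le M/2$ and $\|P_i\|\le B$.

After a reset at time $s$ we have $P_s^*=I$ and $|e_s^*|\le\beta$. By Lemma A.1(a) the solution is regular up to the next reset, and (B.3) shows that there is no next reset. So the window contains at most one.

Suppose that it occurs at a time $i>j-2T$. Then there is none in $[j-4T,i)$, and Lemma A.1(a) shows that the solution is regular on $[j-3T,i]$. Now (B.3) with $s=j-3T$ gives $|e_i|\le M/2$, a contradiction. Thus there is no reset in $(j-2T,j]$. Whether or not there was an earlier one, the solution is regular on that interval.

*Step 3: comparison.* Lemma A.1(c) and (B.1) give, for $i\in[j-T,j]$,
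$$
\|P_i-P_i^\delta\|\le C\delta^{-2}\varepsilon^{2/5}\le C\varepsilon^{1/5}.
$$
The same bound holds for $K_i-K_i^\delta=(P_i-P_i^\delta)H^{\mathsf T}$. By (B.2),
$$
e_{i+1}-e_{i+1}^\delta=F_{i+1}(e_i-e_i^\delta)+(I-K_{i+1}H)r_i-(K_{i+1}-K_{i+1}^\delta)(HA_ie_i^\delta+\eta_{i+1}).
$$
Iterating from time $j-T$, we obtain for $i\in\{j-1,j\}$ that
$$
|e_i-e_i^\delta|\le C\delta^{-1/2}e^{-c\delta T}M+C\delta^{-3/2}\varepsilon^{1/5}\beta\le C\varepsilon^{3/100}.
$$
The bounds for $\widehat P_j$ and $\widehat e_j$ follow from (B.1).

*Step 4: the exceptional event.* For every $j\ge1$ and every outcome, the safeguard and the Lipschitz continuity of $\Psi$ give
$$
|\widehat e_j|\le C/\varepsilon,\qquad \|P_j\|\le\|\widehat P_j\|\le CM^2,\qquad |e_j|\le CM^2(\varepsilon^{-1}+|\eta_j|). \tag{B.4}
$$
By the Cauchy–Schwarz inequality, the contribution of $\Omega_j^c$ to each $L^p$ norm is smaller than any power of $\varepsilon$. ∎

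**Lemma B.2.** *For $j\ge j_\varepsilon/2$, we have $\mathcal R_j\le C\mathcal E_j+C\varepsilon^{3/100}$.*

*Proof.* Differentiating the Gaussian mixture $p_j$ gives $\nabla\log p_j(y_j)=(H\bar m_j-y_j)/\varepsilon^2$. Since $I-HK_j=S_j^{-1}$, we also have $\nabla\log q_j(y_j)=(Hm_j-y_j)/\varepsilon^2$. The Gaussian logarithmic Sobolev inequality [14] states that
$$
\mathrm{KL}(p_j\|q_j)\le\tfrac12\varepsilon^2\|S_j\|\int|\nabla\log(p_j/q_j)|^2\,p_j .
$$
As $(\bar m_j-m_j)/\varepsilon=\mathbb E[e_j\mid Y_j]$, this yields
$$
\mathcal R_j\le\tfrac12\|H\|^2\,\mathbb E\big[\|S_j\|\,|\mathbb E[e_j\mid Y_j]|^2\big].
$$
Finally, $\|S_j\|\le C+\|S_j-S_j^\delta\|$ and $\mathcal E_j=\mathbb E|\mathbb E[e_j\mid Y_j]|^2$. Apply the Cauchy–Schwarz inequality and Lemma B.1. ∎

**Lemma B.3.** *Fix $n\ge1$. Consider a sequence of noise levels $\varepsilon\to0$, times $j\ge j_\varepsilon$ and initial laws along which $\sum_{i<n}\mathcal R_{j-i}\to0$. Then $\limsup\mathcal D_j\le C\theta^{2n}$, with $C$ independent of $n$.*

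*Proof.* *Step 1: two continuous functionals.* Let $\omega=(\varepsilon,m,P,\pi)$, where $\varepsilon\in[0,1]$, $m\in\mathbb R^d$, $P\succeq0$, and $\pi$ is a probability measure with finite second moment. We give $\pi$ the $W_2$ topology. Define
$$
f_i(x)=\int_0^1D\Psi^i(m+t\varepsilon x)\,x\,\mathrm dt,\qquad f=(Hf_1,\dots,Hf_n).
$$
For $\varepsilon>0$ we have $f_i(x)=(\Psi^i(m+\varepsilon x)-\Psi^i(m))/\varepsilon$. Let $A=D\Psi^n(m)$, let $O$ stack the matrices $HD\Psi^i(m)$ for $1\le i\le n$, and let $\gamma=\mathcal N(0,P)$. On $\mathbb R^{kn}$ consider the densities
$$
p_\omega=f_\sharp\pi*\mathcal N(0,I),\qquad g_\omega=O_\sharp\gamma*\mathcal N(0,I).
$$
For $\zeta\in\mathbb R^{kn}$, the corresponding posteriors are
$$
\pi^\zeta(\mathrm dx)\propto e^{-|\zeta-f(x)|^2/2}\pi(\mathrm dx),\qquad
\gamma^\zeta(\mathrm dx)\propto e^{-|\zeta-Ox|^2/2}\gamma(\mathrm dx).
$$
Set
$$
\Phi_1(\omega)=\|p_\omega-g_\omega\|_{L^1},\qquad \Phi_2(\omega,\zeta)=W_2\big((f_n)_\sharp\pi^\zeta,\,A_\sharp\gamma^\zeta\big).
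$$
The maps $f_i$ are jointly continuous in $(\varepsilon,m,x)$ and satisfy $|f_i(x)|\le L^i|x|$. The likelihoods are positive, bounded and continuous. Hence $\Phi_2$ is continuous. By Scheffé's lemma, $p_\omega$ and $g_\omega$ are continuous in $L^1$ as functions of $\omega$, so $\Phi_1$ is continuous too.

*Step 2: the last $n$ observations.* Put $s=j-n$ and take
$$
\omega=\big(\varepsilon,m_s,P_s,\mathrm{Law}(e_s\mid Y_s)\big),\qquad \zeta_i=\frac{y_{s+i}-H\Psi^i(m_s)}{\varepsilon}.
$$
Then $\zeta=f(e_s)+(\eta_{s+1},\dots,\eta_j)$, so $\zeta$ has density $p_\omega$ given $Y_s$. By Bayes' rule, $(f_n)_\sharp\pi^\zeta$ is the true filter $\mu_j$ in the coordinate $(u-\Psi^n(m_s))/\varepsilon$.

Lemma B.1 gives $\mathbb E\int|x|^4\,\mathrm d\pi\le C$, and sets of measures with bounded fourth moments are relatively compact in $W_2$. The same lemma controls the other components, so the sequence $(\omega,\zeta)$ is tight.

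With probability tending to one there is no reset in $[s,j]$. Repeat the Taylor expansion (B.1) about the points $\Psi^i(m_s)$, which are $O(\varepsilon)$ in probability from $u_{s+i}$, and recall that $\delta\to0$. In the coordinates $(u-\Psi^i(m_s))/\varepsilon$, the prediction step then multiplies the mean by $D\Psi(\Psi^i(m_s))$ and conjugates the covariance by that matrix, up to errors vanishing in probability. The analysis step is exactly Kalman's, with datum $\zeta_i$.

By induction over the $n$ steps, the means and covariances of the ensemble filter thus differ by $o(1)$ in probability from those of the Kalman filter for the model $x\sim\gamma$, $\zeta=Ox+\mathcal N(0,I)$. That filter ends at $A_\sharp\gamma^\zeta$, and the product of its forecast densities is $g_\omega$. Let $q(\zeta)$ be the product of the $n$ ensemble forecast densities in the variables $\zeta_i$. We conclude that, in probability,
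$$
\varepsilon^{-1}W_2(\mu_j,\mathsf G\mu_j^K)-\Phi_2(\omega,\zeta)\to0,\qquad \frac{q(\zeta)}{g_\omega(\zeta)}\to1. \tag{B.5}
$$

Given $Y_s$, the function $q$ is a probability density. The chain rule gives $\mathbb E\,\mathrm{KL}(p_\omega\|q)=\sum_{i<n}\mathcal R_{j-i}\to0$. By Pinsker's inequality, $q(\zeta)/p_\omega(\zeta)\to1$ in $L^1(\mathbb P)$. Together with (B.5), this gives
$$
\mathbb E\,\Phi_1(\omega)=2\,\mathbb E\max\Big\{1-\frac{g_\omega(\zeta)}{p_\omega(\zeta)},\,0\Big\}\to0 .
$$

*Step 3: the limit.* Pass to a subsequence along which $\mathcal D_j$ tends to its limit superior and $(\omega,\zeta)$ converges in law. We keep the same letters for the limit. It satisfies
$$
\varepsilon=0,\qquad m\in X,\qquad \|P\|\le B,\qquad \mathbb E\int|x|^2\,\mathrm d\pi\le C,\qquad \Phi_1(\omega)=0 .
$$
By continuity of $\omega\mapsto p_\omega$, the vector $\zeta$ still has density $p_\omega$ given $\omega$. The variables $\varepsilon^{-1}W_2(\mu_j,\mathsf G\mu_j^K)$ have bounded fourth moments by Lemma B.1. Hence (B.5) gives $\mathcal D_j\to\mathbb E\,\Phi_2(\omega,\zeta)^2$.

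At $\varepsilon=0$ we have $f=O$ and $f_n=A$. Dividing characteristic functions in the identity $p_\omega=g_\omega$ gives $O_\sharp\pi=O_\sharp\gamma$. The likelihood depends on $x$ only through $Ox$, so $O_\sharp\pi^\zeta=O_\sharp\gamma^\zeta$ as well. We can therefore couple $x\sim\pi^\zeta$ and $x'\sim\gamma^\zeta$ so that $Ox=Ox'$. Since $m\in X$, (H2) gives $|Ax-Ax'|\le L\theta^n|x-x'|$. Thus
$$
\Phi_2(\omega,\zeta)^2\le2L^2\theta^{2n}\int|x|^2\,\mathrm d(\pi^\zeta+\gamma^\zeta).
$$
Averaging over $\zeta\sim p_\omega=g_\omega$ turns both posteriors back into their priors. Therefore $\mathbb E\,\Phi_2^2\le2L^2\theta^{2n}(C+dB)$. ∎

## C Technical Results for Theorems 2 and 4

We call $\mu_0=\nu$ the *stationary case*, and the setting of Section 3.2 the *attracted case*. In the attracted case, take $(u_0,v_0)$ independent of the noise and put $v_j=\Psi^jv_0$. In the stationary case put $v_j=u_j$.

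**Lemma C.1.** *In the stationary case, $\sup_{j\ge j_\varepsilon/2}|\mathcal K_j-\Lambda_\nu|\to0$ as $\varepsilon\to0$. In the attracted case, $\limsup_{J\to\infty}|\langle\mathcal K\rangle_J-\Lambda_\nu|\to0$ as $\varepsilon\to0$.*

*Proof.* Define the continuous function on $\mathcal A$
$$
\ell^\delta(a)=\tfrac12\Big[\log\det S_0^\delta+\operatorname{tr}\big((S_0^\delta)^{-1}(H\widehat\Sigma_0^\delta H^{\mathsf T}+I)\big)-k\Big].
$$
We have $\iota_j=H\widehat e_j+\eta_j$. The maps $S\mapsto\log\det S$ and $S\mapsto S^{-1}$ are Lipschitz on $\{S\succeq I\}$. Lemma B.1 therefore gives
$$
|\mathcal K_j-\mathbb E\,\ell^\delta(\sigma^ja)|\le C\varepsilon^{3/100},\qquad j\ge j_\varepsilon/2 .
$$
By Lemma A.2, as $\delta\to0$, both $S_0^\delta$ and $H\widehat\Sigma_0^\delta H^{\mathsf T}+I$ converge boundedly to $S_0^0$. By Lemma A.3, it follows that $\mathbb E_\nu\ell^\delta\to\Lambda_\nu$.

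In the stationary case, take $a$ along the two-sided stationary orbit. Then $\mathbb E\,\ell^\delta(\sigma^ja)=\mathbb E_\nu\ell^\delta$ for all $j$, which proves the first claim.

In the attracted case, take $A_j=0$ for $j<0$ and fix $\delta$. The function $\ell^\delta$ is a uniform limit of continuous functions of finitely many coordinates. Evaluated at $\sigma^ja$ with $j$ large, each of these is a fixed continuous function of $u_{j-n}$, for some $n$. Since $|u_j-v_j|\to0$ and $\mathrm{Law}(v_0)\ll\nu$, Birkhoff's theorem shows that the time averages of $\mathbb E\,\ell^\delta(\sigma^ja)$ converge to $\mathbb E_\nu\ell^\delta$. ∎

**Lemma C.2.** *In both cases,*
$$
\limsup_{J\to\infty}\langle\mathcal I\rangle_J\le h_\nu\quad\text{for every }\varepsilon,\qquad
\liminf_{\varepsilon\to0}\ \liminf_{J\to\infty}\langle\mathcal I\rangle_J\ge h_\nu .
$$
*In the stationary case, $\mathcal I_j$ is nonincreasing in $j$.*

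*Proof.* Up to an additive constant, $\mathcal I_j$ is the conditional differential entropy of $y_j$ given $Y_{j-1}$. This is nonincreasing when the data are stationary. In both cases, the chain rule gives
$$
J\langle\mathcal I\rangle_J=\mathsf I(u_0;Y_J)=\mathsf I(u_0,v_0;Y_J).
$$

*Step 1: entropy of itineraries.* Let $\xi$ be a finite Borel partition of $\mathbb R^d$ with $|\xi|$ cells, and let $\xi(v)$ be the cell containing $v$. Put $\Xi_J=(\xi(v_1),\dots,\xi(v_J))$. We claim that $\mathsf H(\Xi_J)/J\to h_\nu(\xi)$, the entropy of $\Psi$ relative to $\xi$. In the stationary case this is the definition.

In the attracted case, let $\nu'=\mathrm{Law}(v_0)$, and let $Z_J$ be the set of initial points with itinerary $\Xi_J$. The Shannon–McMillan–Breiman theorem gives $-J^{-1}\log\nu(Z_J)\to h_\nu(\xi)$ almost surely. By martingale convergence, $\nu'(Z_J)/\nu(Z_J)$ has a finite positive limit $\nu'$-almost surely. Finally, $-J^{-1}\log\nu'(Z_J)$ is uniformly integrable, because
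$$
\mathbb P\big(-\log\nu'(Z_J)>J\log|\xi|+t\big)\le e^{-t}.
$$
Taking expectations proves the claim.

*Step 2: upper bound.* Suppose that the cells meet $X$ in sets of diameter at most $r$. Given $\Xi_J$, compare the law of $Y_J$ with the Gaussian of covariance $\varepsilon^2I$ centred at the images under $H$ of representative points of the cells. This gives
$$
\mathsf I(u_0,v_0;Y_J)\le\mathsf H(\Xi_J)+\mathsf I(u_0,v_0;Y_J\mid\Xi_J)
\le\mathsf H(\Xi_J)+\frac{\|H\|^2}{2\varepsilon^2}\sum_{j=1}^J\mathbb E\,(r+|u_j-v_j|)^2 .
$$
Divide by $J$ and let $J\to\infty$. Then use $h_\nu(\xi)\le h_\nu$ and let $r\to0$.

*Step 3: lower bound.* Suppose that the union $\partial\xi$ of the cell boundaries is $\nu$-null. Since $z_j$ is a function of $Y_J$ for $j\le J$,
$$
\mathsf I(u_0,v_0;Y_J)\ge\mathsf I(\Xi_J;Y_J)\ge\mathsf H(\Xi_J)-\sum_{j=1}^J\mathsf H\big(\xi(v_j)\mid\xi(z_j)\big).
$$
If $\xi(v_j)\ne\xi(z_j)$, then either $|z_j-v_j|>\sqrt\varepsilon$ or $\operatorname{dist}(v_j,\partial\xi)\le\sqrt\varepsilon$. By (2.1), $\limsup_j\mathbb E|z_j-v_j|\le C\varepsilon$. The time-averaged laws of $v_j$ converge to $\nu$ on every Borel set, by stationarity or by Birkhoff's theorem. The time average of $\mathbb P(\xi(v_j)\ne\xi(z_j))$ therefore has limit superior at most
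$$
t_\varepsilon=C\sqrt\varepsilon+\nu\big\{\operatorname{dist}(\cdot,\partial\xi)\le\sqrt\varepsilon\big\},
$$
and $t_\varepsilon\to0$. For small $\varepsilon$, Fano's inequality and concavity give
$$
\liminf_{J\to\infty}\langle\mathcal I\rangle_J\ge h_\nu(\xi)-t_\varepsilon\log|\xi|+t_\varepsilon\log t_\varepsilon+(1-t_\varepsilon)\log(1-t_\varepsilon).
$$
Let $\varepsilon\to0$. Partitions with $\nu$-null boundary exist with arbitrarily small mesh on $X$, and $h_\nu(\xi)\to h_\nu$ as the mesh tends to zero [31, Theorem 8.3]. This proves the lower bound. ∎
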